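\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title[Simons cone and radial nonlocal perimeters]{On the minimality of the Simons cone\\ for every radial nonlocal perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Simons cone in $\R^8$ is shown to minimize the nonlocal perimeter associated with an arbitrary nonnegative radial kernel. The kernel need not be homogeneous, monotone or continuous, and it may have a finite range of interaction. Minimality was known for the classical perimeter and, very recently, for the fractional one. We use a sign condition resembling that of the nonlocal Cahn--Hilliard model with obstacle potential at its critical parameter, where the phase is the sign of a Lagrange multiplier. A sign condition is preserved when kernels are added, so the problem reduces to an inequality on single spheres: the median of $|x|^4-|y|^4$ over any sphere centered in $\{|x|>|y|\}$ exceeds its value at the center. We prove this inequality for all centers and radii. It follows that, for every radial kernel with a finite first moment, singular minimizing cones exist exactly in dimensions eight and higher. We also obtain saddle-shaped global minimizers for a family of local and nonlocal phase-field energies.
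\end{abstract}

\maketitle

\section{Introduction}

The Simons cone appeared in~\cite{Simons} as the first candidate for a singular area-minimizing hypersurface. Writing the points of $\R^8$ as $(x,y)\in\R^4\times\R^4$, it is the zero set of the quartic
\begin{equation}\label{quartic}
\Phi(x,y):=|x|^4-|y|^4 .
\end{equation}
Simons proved that perimeter-minimizing cones in $\R^n$ are flat for $n\leq7$. Bombieri, De Giorgi and Giusti~\cite{BDG} then showed that $\{\Phi>0\}$ is minimizing. Thus, eight is the first dimension in which an interface of least area can be singular.

If the particles of two phases interact at a distance, area is replaced by a nonlocal energy. Given a radial kernel $\gamma\geq0$ and a bounded open set $\Omega\subset\R^n$, let
\begin{equation}\label{perimeter}
\Per_\gamma(v;\Omega):=\frac12\iint_{Q_\Omega}|v(p)-v(q)|\,\gamma(p-q)\dd p\dd q,
\end{equation}
where $Q_\Omega:=\R^{2n}\setminus(\Omega^c\times\Omega^c)$. For a \emph{pure phase} $v=2\chi_E-1$, this is twice the \emph{nonlocal perimeter} of $E$ in $\Omega$. The choice
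\begin{equation}\label{fractional}
\gamma(h)=|h|^{-n-\alpha},\qquad 0<\alpha<1,
\end{equation}
gives the fractional perimeter of~\cite{CRS}. Integrable kernels, often with compact support, are studied in~\cite{MRT}, and the Gaussian gives the energy that underlies threshold dynamics~\cite{EO}.

By symmetry, the Simons cone is a critical point of~\eqref{perimeter} for every radial kernel. In this work we ask for which kernels it is a minimizer, and we show that it is one for all of them.

\subsection{Model setting}
The question is related to the phase-field energy with obstacle potential studied by Burkovska and Gunzburger~\cite{BG}. For an integrable kernel and $c_F>0$, it reads
\begin{equation}\label{GL}
\mathcal E(v;\Omega):=\frac14\iint_{Q_\Omega}(v(p)-v(q))^2\gamma(p-q)\dd p\dd q+\frac{c_F}2\int_\Omega(1-v^2)\dd p,\qquad |v|\leq1 .
\end{equation}
Set $c_\gamma:=\int_{\R^n}\gamma$ and $\xi:=c_\gamma-c_F$. Steady states with zero chemical potential satisfy
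\begin{equation}\label{steady}
\gamma*u-\xi u\in\partial I_{[-1,1]}(u),
\end{equation}
where $I_{[-1,1]}$ is the convex indicator function of $[-1,1]$.

\subsubsection*{Sharp interfaces}
The sharp-interface property in~\cite{BG} concerns the critical value $\xi=0$. There,~\eqref{steady} becomes the bang-bang relation $u\in\sign(\gamma*u)$. The phase is determined by the sign of the multiplier of the obstacle constraint, and it is pure as soon as the multiplier vanishes only on a null set.

The size of the multiplier plays no role in such a relation. Hence, if it holds for two kernels, it holds for their sum, and it is enough to verify it when the interaction takes place at one fixed distance $\rho$. The multiplier $\gamma*u$ only certifies that $u$ is a steady state. To certify that $u=\sign\Phi$ is a global minimizer, we use the multiplier of the convex obstacle problem for~\eqref{perimeter},
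\begin{equation}\label{multiplier}
\lambda(p):=\int_{\R^n}\sign\big(\Phi(q)-\Phi(p)\big)\,\gamma(p-q)\dd q .
\end{equation}
It is a superposition of the spherical means
\begin{equation}\label{mean}
H(p,\rho):=\frac1{|\partial B_\rho|}\int_{\partial B_\rho(p)}\sign\big(\Phi(q)-\Phi(p)\big)\dd\mathcal H^{n-1}(q).
\end{equation}
The problem for all radial kernels therefore reduces to the single statement
\begin{equation}\label{median}
\sign H(p,\rho)=\sign\Phi(p)\qquad\text{for all }p\text{ and all }\rho>0 .
\end{equation}

\subsection{Contribution and related works}
The main contribution of this work is the proof of~\eqref{median} (see Theorem~\ref{thm:median}). It implies that, for every $n\geq8$ and every radial kernel, $\sign\Phi$ is the unique minimizer of~\eqref{perimeter} with its own exterior values (see Theorem~\ref{thm:main}). The same holds for~\eqref{GL} when $\xi\leq0$ (see Corollary~\ref{cor:sharp}). For kernels with a finite first moment, the dimension eight is optimal (see Theorem~\ref{thm:dimension}). To our knowledge, no singular minimizer was previously known for any radial kernel of finite range, in any dimension.

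The closest results concern the fractional kernel~\eqref{fractional}. Stability of nonlocal Simons and Lawson cones was studied in~\cite{DdPW,FS,GQWZ}. Cabr\'e~\cite{Cabre} developed calibrations for nonlocal perimeters with general kernels, and posed the problem of finding a foliation by sub- and supersolutions that has the Simons cone as a leaf. Very recently, Novaga and Paolini~\cite{NP} proved that the cone minimizes the fractional perimeter for $\alpha$ close to $1$. Del Pino and Wei~\cite{dPW} proved this for every $\alpha\in(0,1)$, and also constructed a non-affine entire fractional minimal graph. Palatucci~\cite{Pal} found a singular fractional minimizing cone in $\R^7$.

Theorem~\ref{thm:main} contains the minimality results of~\cite{NP,dPW}, and yields that of~\cite{BDG} in the local limit. It does not follow from them by superposition, since a kernel of finite range is not a positive mixture of powers, or even of Gaussians. The inequality~\eqref{median} solves Cabr\'e's problem in $\R^8$ with one foliation that works for all radial kernels.

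Two of our ingredients are known. The level sets of~\eqref{quartic} were used by De Philippis and Paolini~\cite{DP} in their short proof of the classical theorem, and their inequality corresponds to the limit $\rho\to0$ in~\eqref{median}. The passage from a foliation to minimality, Proposition~\ref{prop:multiplier} below, is the calibration argument of~\cite{Cabre,Pag}. The new work is the proof of~\eqref{median} at every radius.

Section~\ref{sec:prelim} contains the assumptions and the variational setting. The spherical means are analyzed in Section~\ref{sec:spheres}, and the minimality results are derived in Section~\ref{sec:minimality}. Section~\ref{sec:examples} gives examples, including diffuse interfaces, and Section~\ref{sec:conclusion} lists some questions that remain open.

\section{Preliminaries}\label{sec:prelim}
We write $a_+:=\max\{a,0\}$ and set $\sign0:=0$. For $n>8$, we regard $\Phi$ as a function of the first eight coordinates.

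\subsection{Nonlocal energies}
We assume that the kernel is measurable and satisfies
\begin{equation}\label{H1}
\gamma(h)=\hat\gamma(|h|)\geq0,\qquad 0<\int_{\R^n}\min\{1,|h|\}\,\gamma(h)\dd h<\infty. \tag{H1}
\end{equation}
Then $\Per_\gamma(u;\Omega)$ is finite for every bounded $u\in BV_{\rm loc}(\R^n)$. For the optimality of the dimension only, we also require
\begin{equation}\label{H2}
\int_{\R^n}|h|\,\gamma(h)\dd h<\infty. \tag{H2}
\end{equation}
For a pure phase $u$, that is, a function with $|u|=1$ a.e., the admissible set is
\[
\mathcal K(u,\Omega):=\{v\in L^\infty(\R^n)\colon |v|\leq1\text{ a.e.},\ v=u\text{ a.e. in }\Omega^c\}.
\]
We call a set $E$ \emph{minimizing} if $u=2\chi_E-1$ satisfies $\Per_\gamma(u;\Omega)\leq\Per_\gamma(v;\Omega)$ for every bounded open $\Omega$ and every pure phase $v\in\mathcal K(u,\Omega)$.

\begin{proposition}\label{prop:energy}
Let $\gamma\in L^1(\R^n)$ satisfy~\eqref{H1}, let $\xi\leq0$, and let $u$ be a pure phase. Then $\mathcal E(v;\Omega)\geq\Per_\gamma(v;\Omega)$ for all $v\in\mathcal K(u,\Omega)$, with equality if $v$ is a pure phase.
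\end{proposition}
\begin{proof}
Since $1-v^2$ vanishes outside $\Omega$, expanding the square gives
\[
\mathcal E(v;\Omega)=\frac12\iint_{Q_\Omega}\big(1-v(p)v(q)\big)\gamma(p-q)\dd p\dd q-\frac\xi2\int_\Omega(1-v^2)\dd p .
\]
For $a,b\in[-1,1]$ we have $1-ab\geq|a-b|$, with equality if $|a|=|b|=1$.
\end{proof}

\subsection{Variational formulation}
The complementarity condition for the multiplier~\eqref{multiplier} is sufficient for global minimality.

\begin{proposition}\label{prop:multiplier}
Let $n\geq8$, let $\gamma\in L^1(\R^n)$ satisfy~\eqref{H1}, and set $u:=\sign\Phi$. Suppose that $\lambda\in\partial I_{[-1,1]}(u)$ a.e., that is, $\lambda u\geq0$. Then
\begin{equation}\label{gap}
\Per_\gamma(v;\Omega)\geq\Per_\gamma(u;\Omega)+\int_\Omega|\lambda|\,|v-u|\dd p\qquad\text{for all }v\in\mathcal K(u,\Omega).
\end{equation}
\end{proposition}
\begin{proof}
Let $\omega(p,q):=\sign(\Phi(q)-\Phi(p))$ and $\varphi:=v-u$. We have $|v(q)-v(p)|\geq\omega(p,q)(v(q)-v(p))$, with equality for $v=u$. Since $\omega$ is antisymmetric and $\varphi$ vanishes outside $\Omega$,
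\[
\Per_\gamma(v;\Omega)-\Per_\gamma(u;\Omega)\geq\frac12\iint_{\R^{2n}}\omega(p,q)\big(\varphi(q)-\varphi(p)\big)\gamma(p-q)\dd p\dd q=-\int_\Omega\lambda\varphi\dd p .
\]
Finally, $-\lambda\varphi=|\lambda|(1-uv)=|\lambda|\,|v-u|$ a.e.
\end{proof}

\subsection{Semicircle means}
One coordinate of a uniformly distributed point of the unit sphere in $\R^4$ follows the semicircle law. We denote the corresponding mean by
\[
\av{\varphi(z)}:=\frac2\pi\int_{-1}^1\varphi(z)\sqrt{1-z^2}\dd z,\qquad\text{so that}\quad\av{z^2}=\tfrac14,\quad\av{z^4}=\tfrac18,\quad\av{z^6}=\tfrac5{64}.
\]
The function $\Psi(a):=\av{\sign(a-z)}$ is odd and of class $C^1$, with
\begin{equation}\label{Psi}
\Psi'(a)=\frac4\pi\sqrt{(1-a^2)_+}\,.
\end{equation}
Let $T\geq0$, $c_0\geq0$ and $X:=T/(1+T)$. If $c_0^2X<1$, completing the square gives
\begin{equation}\label{square}
\frac2\pi\int_{-1}^1\varphi(c)\sqrt{\big(1-c^2-T(c-c_0)^2\big)_+}\dd c=\frac{1-c_0^2X}{\sqrt{1+T}}\av{\varphi(c_0X+lz)},
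\end{equation}
where $l:=\sqrt{(1-X)(1-c_0^2X)}\leq1$ and $[c_0X-l,c_0X+l]\subset[-1,1]$. If $c_0^2X\geq1$, the left-hand side vanishes.

We also use the Chebyshev polynomials of the second kind, $U_0=1$, $U_1=2z$, $U_2=4z^2-1,\dots$, which are orthonormal for $\av{\cdot}$. They satisfy $2zU_j=U_{j+1}+U_{j-1}$ and
\begin{equation}\label{generating}
\frac1{1+2dz+d^2}=\sum_{j\geq0}(-d)^jU_j(z),\qquad |z|\leq1,\quad 0\leq d<1 .
\end{equation}
By the recurrence, $\av{z^iU_j}\geq0$ for all $i,j$, and $\av{z^iU_j}=0$ if $i-j$ is odd.

\section{Spherical means: Reduction, estimates and a sign condition}\label{sec:spheres}
In this section we prove~\eqref{median}. We first move the center of the sphere to a fixed point. We then treat separately the spheres that do not enclose the origin and those that do.

\subsection{Reduction to a fixed center}
Let $e_1$ be the first coordinate vector of $\R^4$, and let $S_\rho\subset\R^8$ be the sphere of radius $\rho$ centered at $(e_1,0)$. For $(x,y)\in S_\rho$, we set
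\begin{equation}\label{Xi}
s:=|x|,\qquad t:=|y|,\qquad R:=s^2+t^2,\qquad \Xi:=\frac{s^2-t^2-1/R}{2st}.
\end{equation}
For $\tau>0$, let $m_\rho(\tau)$ be the mean of $\Psi(\tau\Xi)$ over $S_\rho$.

\begin{proposition}\label{prop:reduction}
Let $p=(x_0,y_0)\in\R^8\setminus\{0\}$ with $(|x_0|,|y_0|)=|p|(\cos\theta,\sin\theta)$ and $0\leq\theta<\pi/4$. Then
\[
H(p,\rho|p|)=m_\rho(\cot2\theta),
\]
where for $\theta=0$ the right-hand side means $\lim_{\tau\to\infty}m_\rho(\tau)$.
\end{proposition}
\begin{proof}
By homogeneity and the $O(4)\times O(4)$ invariance of $\Phi$, we may take $p=(e_1\cos\theta,e_1\sin\theta)$. The rotation
\[
(x,y)\mapsto q=(x\cos\theta-y\sin\theta,\ x\sin\theta+y\cos\theta)
\]
maps $S_\rho$ onto $\partial B_\rho(p)$. Since $\Phi(p)=\cos2\theta$, we have
\[
\Phi(q)-\Phi(p)=R\big[(s^2-t^2-1/R)\cos2\theta-2\,x\cdot y\,\sin2\theta\big].
\]
For $\theta>0$, this has the sign of $\Xi\cot2\theta-x\cdot y/(st)$. Given $x$, the direction $y/t$ is uniformly distributed, so $x\cdot y/(st)$ follows the semicircle law. Averaging over this direction gives the claim. For $\theta=0$ the sign is that of $\Xi$, and we use dominated convergence.
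\end{proof}

In the coordinates $s$, $t$ and $z:=x\cdot e_1/s$, the Lebesgue measure of $\R^8$ is a constant multiple of $s^3t^3\sqrt{1-z^2}\dd s\dd t\dd z$. The squared distance to $(e_1,0)$ is $R-2sz+1$. Hence, up to a factor that depends only on $\rho$, the uniform measure on $S_\rho$ is
\begin{equation}\label{law}
\delta_0(R-2sz+1-\rho^2)\,s^3t^3\sqrt{1-z^2}\dd s\dd t\dd z ,
\end{equation}
where $\delta_0$ is the Dirac mass.

\subsection{Small spheres}
For $\rho\leq1$, we decompose the $(s,t)$-plane into half circles centered at $(1,0)$. The required inequality holds on each of them.

\begin{proposition}\label{prop:circle}
Let $0<d<1$, and let $t=\sqrt{d^2-(s-1)^2}$ in~\eqref{Xi}. Then
\[
I_d(\tau):=\int_{1-d}^{1+d}\Psi(\tau\Xi)\,s^{3/2}t^2\dd s
\]
is positive and increasing for $\tau>0$.
\end{proposition}
\begin{proof}
\textbf{The zero of $\Xi$.}
Set $\epsilon:=1-d^2\in(0,1)$. On the half circle we have $R=2s-\epsilon$ and $\Xi=N(s)/t$, where
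\[
sN(s)=s^2-\frac12\Big(R+\frac1R\Big)=s^2-s+\frac\epsilon2-\frac1{2R}.
\]
This formula defines $N$ for all $s>\epsilon/2$, and $1-d-\epsilon/2=(1-d)^2/2>0$. The first expression shows that $N(1)<0$. Since $\epsilon-(\frac{12}5-\epsilon)^{-1}$ is increasing on $[0,1]$, the second gives $\frac65N(\frac65)\geq\frac6{25}-\frac5{24}>0$. Thus $N$ has a zero
\[
s_*=1+\delta,\qquad 0<\delta<\tfrac15 .
\]
Let $\nu:=1/R(s_*)$, so that $\frac25<\nu<1$, and let $t_*^2:=R(s_*)-s_*^2=d^2-\delta^2$. From $N(s_*)=0$ we obtain
\begin{equation}\label{zero}
s_*^2=\frac{1+\nu^2}{2\nu},\qquad t_*^2=\frac{1-\nu^2}{2\nu}>0,\qquad s_*^4-t_*^4=1 .
\end{equation}
In particular, $\delta<d$. Subtracting from $sN(s)$ its value at $s_*$, we find
\begin{equation}\label{factor}
N(s)=(s-s_*)M(s),\qquad M(s):=1+\frac\delta s+\frac\nu{sR}.
\end{equation}
The function $M$ is positive and decreasing.

\textbf{Reduction to semicircle means.}
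Let
\[
P(s):=s^{3/2}N(s)=s^{5/2}-s^{3/2}+\frac\epsilon2s^{1/2}-\frac{s^{1/2}}{2R},\qquad T:=\tau^2M(s_*)^2 .
\]
By~\eqref{factor}, we have $\tau^2N^2\leq T(s-s_*)^2$ where $P>0$, and the reverse inequality where $P<0$. Therefore, by~\eqref{Psi},
\[
I_d'(\tau)=\frac4\pi\int P\sqrt{(t^2-\tau^2N^2)_+}\dd s\geq\frac4\pi\int P\sqrt{\big(t^2-T(s-s_*)^2\big)_+}\dd s .
\]
We apply~\eqref{square} with $c=(s-1)/d$ and $c_0=\delta/d$. With $Y:=1/(1+T)$, the last integral is a positive multiple of
\[
J(Y):=\av{P(s_*-\zeta)},\qquad \zeta:=\delta Y+z\sqrt{t_*^2Y+\delta^2Y^2}.
\]
Since $I_d(0)=0$, it suffices to show that $J>0$ on $(0,1]$.

\textbf{Concavity.}
Write $P(s_*-\zeta)=\sum_{j\geq1}\beta_j\zeta^j$. The series converges for $|\zeta|<s_*-\epsilon/2$, and hence uniformly in the range $|\zeta|\leq\delta+d$ that we need. Note that
\[
\frac{s^{1/2}}R=\frac12\sum_{i\geq0}\Big(\frac\epsilon2\Big)^is^{-i-1/2}.
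\]
Each of the functions $s^{5/2}$, $-s^{3/2}$, $s^{1/2}$ and $-s^{-i-1/2}$ becomes negative when $(-\partial_s)^j$ is applied to it with $j\geq3$. Thus $\beta_j<0$ for all $j\geq3$.

Only even powers of $z$ contribute to $\av{\zeta^j}$. Hence, $\av{\zeta^j}/Y$ is a polynomial in $Y$ of degree at most $j-1$ with nonnegative coefficients. It is affine for $j=1,2$. For $j\geq3$, it is convex on $[0,1]$ and vanishes at $Y=0$. We conclude that $J(Y)/Y$ is concave on $(0,1]$, and it remains to examine the two endpoints.

\textbf{Endpoint $Y=0$.}
Here $J(Y)/Y$ tends to $\beta_1\delta+\beta_2t_*^2/4$. By~\eqref{factor}, $P=(s-s_*)f$ with $f=s^{1/2}(s+\delta+\nu/R)$, so that $\beta_1=-f(s_*)$ and $\beta_2=f'(s_*)$. Using $\delta<\frac15$ and $\delta+\nu^2\geq s_*\nu^2$, we find
\begin{align*}
s_*^{-1/2}f(s_*)&=1+2\delta+\nu^2\leq\big(1+\tfrac32\delta\big)\big(\tfrac{11}{10}+\nu^2\big),\\
s_*^{-1/2}f'(s_*)&=\frac32+\frac{\delta+\nu^2}{2s_*}-2\nu^3\geq\frac12(1-\nu)(3+3\nu+4\nu^2).
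\end{align*}
By~\eqref{zero}, $4\delta(1+\frac32\delta)\leq s_*^4-1=t_*^4$. Consequently,
\begin{align*}
\frac{4\beta_1\delta+\beta_2t_*^2}{s_*^{1/2}t_*^2}
&\geq\frac12(1-\nu)(3+3\nu+4\nu^2)-\frac{1-\nu^2}{2\nu}\Big(\frac{11}{10}+\nu^2\Big)\\
&=\frac{1-\nu}{2\nu}\Big(3\nu^3+2\nu^2+\frac{19}{10}\nu-\frac{11}{10}\Big),
\end{align*}
which is positive because $\nu>\frac25$.

\textbf{Endpoint $Y=1$.}
Here $J(1)=\av{P(1+dz)}$. For $s=1+dz$ we have $R=1+2dz+d^2$, and~\eqref{generating} gives
\[
\frac{2P}{\sqrt s}=2s^2-R-\frac1R=-\frac{d^2}2+2d\,U_1-\frac{d^2}2U_2-\sum_{j\geq3}(-d)^jU_j .
\]
Let $a_j:=\av{U_j(z)\sqrt{1+dz}}$. For $i\geq1$, the coefficient of $z^i$ in the binomial series of $\sqrt{1+dz}$ has the sign $(-1)^{i-1}$. By the properties of $\av{z^iU_j}$ recalled in Section~\ref{sec:prelim},
\[
a_0<1,\qquad a_1\geq\frac d4,\qquad (-1)^ja_j\leq0\quad\text{for }j\geq2 .
\]
Hence $2J(1)\geq-\frac{d^2}2a_0+2d\,a_1>0$, which completes the proof.
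\end{proof}

\begin{theorem}[Small spheres]\label{thm:small}
Let $0<\rho\leq1$. Then $m_\rho$ is bounded below by a positive increasing function of $\tau>0$.
\end{theorem}
\begin{proof}
Let $d^2:=(s-1)^2+t^2=R-2s+1$. Integrating~\eqref{law} in $z$, we see that $(s,t)$ has a density proportional to
\[
s\,t^3\sqrt{\big(4s^2-(R+1-\rho^2)^2\big)_+}=s\,t^3\sqrt{\big((\rho^2-d^2)(4s+d^2-\rho^2)\big)_+}\,.
\]
Since $4s+d^2=(s+1)^2+t^2>\rho^2$, this density is positive exactly on the half disk $\{d<\rho,\ t>0\}$. In the variables $(s,d)$ it is proportional to
\[
d\sqrt{\rho^2-d^2}\;\mu_d(s)\,s^{3/2}t^2,\qquad \mu_d(s):=\sqrt{1-\frac{\rho^2-d^2}{4s}}\,.
\]
For fixed $d$, the function $\mu_d$ is positive and increasing, and by~\eqref{factor}, $\Psi(\tau\Xi)$ has the sign of $s-s_*$. Thus
\[
\int_{1-d}^{1+d}\mu_d(s)\Psi(\tau\Xi)\,s^{3/2}t^2\dd s\geq\mu_d(s_*)I_d(\tau).
\]
We integrate over $d\in(0,\rho)$ and apply Proposition~\ref{prop:circle}.
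\end{proof}

\subsection{Large spheres}
For $\rho>1$, the sphere is a radial graph over the origin. We regard the term $1/R$ in~\eqref{Xi} as a loss, and compare it with the gain that comes from the asymmetry of the sphere in $s$ and $t$.

\begin{theorem}[Large spheres]\label{thm:large}
Let $\rho>1$. Then there is $C_\rho>0$ such that $m_\rho(\tau)\geq C_\rho\,\tau/\sqrt{1+\tau^2}$ for all $\tau>0$.
\end{theorem}
\begin{proof}
\textbf{Polar coordinates.}
Set $b:=\rho^2-1$ and $D:=2\tau/\sqrt{1+\tau^2}$, and introduce
\[
r:=\sqrt R,\qquad c:=\frac{s^2-t^2}R,\qquad \kappa:=\frac{1+c}2,\qquad a:=z\sqrt\kappa .
\]
The equation of $S_\rho$ is $r^2-2ar=b$, that is, $r=a+\sqrt{a^2+b}$. The measure $s^3t^3\dd s\dd t$ is a multiple of $r^7(1-c^2)\dd r\dd c$. Let
\[
W:=\frac{r^7}{\sqrt{a^2+b}},\qquad V:=r^{-4},\qquad A:=WV=\frac{r^3}{\sqrt{a^2+b}},
\]
which are positive functions of $a$ alone. We have $\Xi=(c-V)/\sqrt{1-c^2}$. Integrating~\eqref{law} in $r$, we see that, up to a positive factor depending only on $\rho$, $m_\rho(\tau)$ equals
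\[
\int_{-1}^1(1-c^2)\av{W\,\Psi\Big(\frac{\tau(c-V)}{\sqrt{1-c^2}}\Big)}\dd c=G-L_+-L_- .
\]
Here, by~\eqref{Psi},
\begin{align*}
G&:=\int_{-1}^1(1-c^2)\av W\,\Psi\Big(\frac{\tau c}{\sqrt{1-c^2}}\Big)\dd c,\qquad
L_\pm:=\int_0^1\av{\mathbf 1_{\{\pm z>0\}}\,\ell(z,\sigma)}\dd\sigma,\\
\ell(z,\sigma)&:=\frac{4\tau}\pi\int_{-1}^1A\,\sqrt{\big(1-c^2-\tau^2(c-\sigma V)^2\big)_+}\dd c .
\end{align*}
As functions of $a$, the even parts of $W$ and $A$ are $b^3+24b^2a^2+80ba^4+64a^6$ and $b+4a^2$, respectively. Therefore,
\begin{equation}\label{averages}
\av W=b^3+6b^2\kappa+10b\kappa^2+5\kappa^3,\qquad\av A=b+\kappa .
\end{equation}

\textbf{Gain.}
Only the part of $\av W$ that is odd in $c$ contributes to $G$. It equals $(3b^2+5b+\frac{15}8)c+\frac58c^3$. We integrate by parts, using
\begin{gather*}
c(1-c^2)=-\tfrac14\partial_c(1-c^2)^2,\qquad c^3(1-c^2)=-\tfrac1{12}\partial_c\big[(1-c^2)^2(1+2c^2)\big],\\
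(1-c^2)^2\,\partial_c\Psi\Big(\frac{\tau c}{\sqrt{1-c^2}}\Big)=\frac{4\tau}\pi\sqrt{\big(1-(1+\tau^2)c^2\big)_+}\,.
\end{gather*}
The last function has integral $D$. Since $1+2c^2\geq1$ and $\frac{15}{32}+\frac5{96}=\frac{25}{48}$, we obtain
\begin{equation}\label{gain}
G\geq\Big(\frac34b^2+\frac54b+\frac{25}{48}\Big)D .
\end{equation}

\textbf{Loss for $z>0$.}
Fix $z,\sigma\in(0,1)$, and now regard $V$ and $A$ as functions of $c\in(-1,1]$. Let $\eta:=a/(2\sqrt{a^2+b})\in(0,\frac12)$. From $(1+c)a'=a/2$ we compute
\[
(1+c)\frac{\eta'}\eta=\frac12-2\eta^2,\qquad (1+c)\frac{V'}V=-4\eta,\qquad (1+c)\frac{A'}A=3\eta-2\eta^2 .
\]
Thus $\eta$ increases and $\eta/(1+c)$ decreases, so that $V$ is decreasing and log-convex, hence convex. One more differentiation gives $(1+c)^2A''/A=-\frac32\eta(1-2\eta)^3$, so that $A$ is concave.

If $\sigma V(1)>1$, lowering $\sigma$ to $1/V(1)$ decreases $|c-\sigma V|$ at every point, and so does not decrease $\ell$. For an upper bound on $\ell$ we may therefore assume that $\sigma V(c_0)=c_0$ for some $c_0\in(0,1]$. Let $\eta_0:=\eta(c_0)$ and $\kappa_0:=(1+c_0)/2>\frac12$. Since $\eta$ increases and $2\eta_0<1$,
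\[
\frac{V(1)}{V(c_0)}\leq\kappa_0^{4\eta_0}\leq1-2\eta_0(1-\kappa_0^2).
\]
By the convexity of $V$, for all $c\in(-1,1)\setminus\{c_0\}$,
\[
\frac{c-\sigma V(c)}{c-c_0}\geq1+\sigma\,\frac{V(c_0)-V(1)}{1-c_0}\geq1+\eta_0c_0(1+\kappa_0)\geq k,
\]
where $k:=1+\beta$ and $\beta:=\frac32\eta_0c_0$. If $c_0=1$, the difference quotient of $V$ is to be read as $-V'(1)$, and the same bound holds. We now apply~\eqref{square} with $T=k^2\tau^2$, followed by Jensen's inequality for $A$. Since $(1+\tau^2)/(1+T)=1-X+X/k^2$, this yields
\begin{equation}\label{ell}
\ell\leq D\,(1-c_0^2X)\sqrt{1-X+X/k^2}\;A(c_0X).
\end{equation}

The function $3\eta-2\eta^2$ is increasing and at most $1$ on $[0,\frac12]$, and $\frac32\eta-2\eta^2\leq\frac9{32}$. Hence,
\[
\frac{A(c_0X)}{A(0)}\leq(1+c_0X)^{3\eta_0-2\eta_0^2}\leq1+(3\eta_0-2\eta_0^2)c_0X\leq(1+\beta X)\big(1+\tfrac9{32}c_0X\big).
\]
Moreover, expanding the product gives
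\[
(1+\beta X)^2\Big(1-X+\frac X{k^2}\Big)=1+\beta^2X(1-X)\,\frac{2k+1+(k^2-1)X}{k^2}.
\]
The last fraction is at most $3$, and $3\beta^2\leq2c_0^2$. So the right-hand side is at most $\exp(2c_0^2X(1-X))$. Inserting these bounds in~\eqref{ell}, we arrive at
\[
\ell\leq D\,A(0)\exp\Big(\frac9{32}c_0X-c_0^2X^2\Big)\leq D\,A(0)\exp\Big(\frac{81}{4096}\Big)\leq\frac{25}{24}D\,A(0).
\]
By~\eqref{averages} with $c=0$, it follows that
\begin{equation}\label{lossplus}
L_+\leq\frac{25}{24}\Big(b+\frac12\Big)D .
\end{equation}

\textbf{Loss for $z<0$.}
For fixed $c$, we change variables from $z$ to $a$. We use $\sqrt{1-z^2}\dd z\leq\kappa^{-1/2}\dd a$ and extend the integral to all $a<0$. With $\varphi(c):=\sqrt{2/(1+c)}$, this gives
\[
L_-\leq\frac2\pi\int_0^1\int_{-\infty}^0A\left[\frac{4\tau}\pi\int_{-1}^1\varphi(c)\sqrt{\big(1-c^2-\tau^2(c-\sigma V)^2\big)_+}\dd c\right]\dd a\dd\sigma ,
\]
where $A$ and $V$ no longer depend on $c$. We apply~\eqref{square} with $T=\tau^2$ and $c_0=\sigma V$. Since $\varphi$ is decreasing and convex,
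\[
\av{\varphi(c_0X+lz)}\leq\av{\varphi(lz)}\leq\av{\varphi(z)}=\frac{16}{3\pi}.
\]
The bracket is therefore at most $16D/(3\pi)$. Also, $A\dd a=r^2\dd r$, so that $\int_{-\infty}^0A\dd a=b^{3/2}/3$. Thus
\begin{equation}\label{lossminus}
L_-\leq\frac{32}{9\pi^2}\,b^{3/2}D\leq\frac25b^{3/2}D\leq\frac15(b+b^2)D .
\end{equation}

\textbf{Conclusion.}
Combining~\eqref{gain},~\eqref{lossplus} and~\eqref{lossminus}, we obtain
\[
G-L_+-L_-\geq\Big(\frac{11}{20}b^2+\frac1{120}b\Big)D . \qedhere
\]
\end{proof}

\subsection{The sign condition}

\begin{theorem}[Median inequality]\label{thm:median}
Let $n\geq8$. Then $\sign H(p,\rho)=\sign\Phi(p)$ for every $p\in\R^n$ and every $\rho>0$.
\end{theorem}
\begin{proof}
Let $n=8$. If $\Phi(p)>0$, then $H(p,\rho)>0$ by Proposition~\ref{prop:reduction} and Theorems~\ref{thm:small} and~\ref{thm:large}. This includes the case $\theta=0$, since both lower bounds increase with $\tau$. Exchanging $x$ and $y$ reverses the signs of $\Phi$ and $H$, which settles the case $\Phi(p)<0$. If $\Phi(p)=0$, the exchange maps $p$ to a point of its own $O(4)\times O(4)$ orbit, and so $H(p,\rho)=0$.

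For $n>8$, the uniform measure on a sphere projects to a radial probability density on $\R^8$. Thus $H(p,\rho)$ is an average of eight-dimensional spherical means with a common center.
\end{proof}

\section{Nonlocal problem: Minimality, uniqueness and the critical dimension}\label{sec:minimality}
We now superpose the spherical means. By Theorem~\ref{thm:median}, the integrand in
\begin{equation}\label{lambda}
\lambda(p)=|\partial B_1|\int_0^\infty H(p,\rho)\,\hat\gamma(\rho)\rho^{n-1}\dd\rho
\end{equation}
does not change sign. So~\eqref{lambda} defines $\lambda(p)\in[-\infty,\infty]$ for every kernel satisfying~\eqref{H1}, and it agrees with~\eqref{multiplier} for integrable kernels.

\subsection{Minimality and uniqueness}

\begin{theorem}[Minimality]\label{thm:main}
Let $n\geq8$, let $\gamma$ satisfy~\eqref{H1}, and let $u:=\sign\Phi$. Then $\sign\lambda=u$, and~\eqref{gap} holds for every bounded open set $\Omega$. In particular, $\{|x|>|y|\}\times\R^{n-8}$ is minimizing, and $u$ is the only minimizer of $\Per_\gamma(\cdot\,;\Omega)$ in $\mathcal K(u,\Omega)$.
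\end{theorem}
\begin{proof}
The identity $\sign\lambda=u$ follows from~\eqref{lambda} and Theorem~\ref{thm:median}. For large $j$, the kernel $\gamma_j:=\gamma\mathbf 1_{\{|h|>1/j\}}$ is integrable and satisfies~\eqref{H1}, and its multiplier $\lambda_j$ has the sign of $u$. Proposition~\ref{prop:multiplier} gives~\eqref{gap} for $\gamma_j$. The three integrands in this inequality increase with $j$, so~\eqref{gap} for $\gamma$ follows by monotone convergence. Since $\Per_\gamma(u;\Omega)<\infty$ and $\{\lambda=0\}$ is a null set, every minimizer coincides with $u$ a.e.
\end{proof}

\begin{corollary}[Sharp interfaces]\label{cor:sharp}
Suppose, in addition, that $\gamma\in L^1(\R^n)$. Then $u=\sign(\gamma*u)$ on $\{\Phi\neq0\}$. For every $\xi\leq0$, the function $u$ solves~\eqref{steady} a.e.\ and is the only minimizer of $\mathcal E(\cdot\,;\Omega)$ in $\mathcal K(u,\Omega)$.
\end{corollary}
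\begin{proof}
If $\Phi(p)>0$, then $u(q)\geq\sign(\Phi(q)-\Phi(p))$ for all $q$, and so $(\gamma*u)(p)\geq\lambda(p)>0$. The case $\Phi(p)<0$ is symmetric, and~\eqref{steady} follows. Minimality and uniqueness follow from Proposition~\ref{prop:energy} and Theorem~\ref{thm:main}.
\end{proof}

\subsection{The critical dimension}
For kernels of short range, a standard blow-down argument shows that the dimension cannot be lowered. We use the following result of Bourgain, Brezis and Mironescu~\cite{BBM} and D\'avila~\cite{Davila}. Let $\gamma$ satisfy~\eqref{H1}--\eqref{H2}, set $\gamma_\varepsilon(h):=\varepsilon^{-n-1}\gamma(h/\varepsilon)$, and let $B$ be a ball. Then, for every $v\in L^1(B)$,
\begin{equation}\label{BBM}
\lim_{\varepsilon\to0}\iint_{B\times B}|v(p)-v(q)|\,\gamma_\varepsilon(p-q)\dd p\dd q=C_{n,\gamma}\,|Dv|(B).
\end{equation}
Here $C_{n,\gamma}>0$, and the total variation $|Dv|(B)$ is $+\infty$ if $v\notin BV(B)$.

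\begin{theorem}[Critical dimension]\label{thm:dimension}
Let $\gamma$ satisfy~\eqref{H1}--\eqref{H2}. A minimizing cone other than $\emptyset$, $\R^n$ or a half-space exists if and only if $n\geq8$.
\end{theorem}
\begin{proof}
For $n\geq8$, such a cone is given by Theorem~\ref{thm:main}.

Conversely, let $E$ be a minimizing cone and $u:=2\chi_E-1$. By scale invariance, $E$ is minimizing for every $\gamma_\varepsilon$. Comparison with the function that equals $1$ in a ball $B$ and $u$ outside gives
\[
\Per_{\gamma_\varepsilon}(u;B)\leq2\int_B\int_{B^c}\gamma_\varepsilon(p-q)\dd q\dd p\leq2|\partial B|\int_{\R^n}|h|\gamma(h)\dd h .
\]
By~\eqref{BBM}, $u\in BV(B)$. Now let $v\in BV(B)$ be a pure phase that equals $u$ outside a compact set $K\subset B$, and let $r_0:=\operatorname{dist}(K,B^c)$. The contributions of $Q_B\setminus(B\times B)$ to the energies of $u$ and $v$ differ by at most
\[
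2|K|\int_{|h|\geq r_0}\gamma_\varepsilon(h)\dd h\leq\frac{2|K|}{r_0}\int_{|h|\geq r_0/\varepsilon}|h|\gamma(h)\dd h,
\]
which tends to zero. Thus~\eqref{BBM} yields $|Du|(B)\leq|Dv|(B)$, and $E$ minimizes the classical perimeter. For $n\leq7$, every nontrivial perimeter-minimizing cone is a half-space~\cite{Simons}.
\end{proof}

\begin{remark}
Assumption~\eqref{H2} cannot be dropped from Theorem~\ref{thm:dimension}, because of the fractional example in $\R^7$ of~\cite{Pal}. The blow-down argument, applied to the cone of Theorem~\ref{thm:main}, recovers the classical minimality of the Simons cone.
\end{remark}

\section{Examples}\label{sec:examples}
Throughout this section, $n\geq8$ and $u=\sign\Phi$.

\subsection*{Example 1}
Every radial integrable kernel of finite range satisfies~\eqref{H1}--\eqref{H2}. This includes the truncated Gaussians used in~\cite{BG}, the indicator function of a ball, and the indicator function of an arbitrarily thin annulus. For each of them, singular minimizing cones first occur in dimension eight, and~\eqref{GL} with $\xi=0$ has a global minimizer whose sharp interface is singular. The same is true for the full Gaussian.

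\subsection*{Example 2}
The kernel~\eqref{fractional} satisfies~\eqref{H1}, so Theorem~\ref{thm:main} gives another proof of~\cite[Theorem~1.1]{dPW}. It applies equally to the truncated kernel $|h|^{-n-\alpha}\mathbf 1_{\{|h|<1\}}$ and to the tempered kernel $|h|^{-n-\alpha}e^{-|h|}$. Both also satisfy~\eqref{H2}.

\subsection*{Example 3}
The freedom in the choice of kernel allows us to treat some diffuse interfaces. Let $\varepsilon\geq0$, and let $\gamma\geq0$ be radial and integrable, with $\varepsilon+c_\gamma>0$. We consider the energy with double-parabola potential,
\[
\mathcal F(v;\Omega):=\frac12\int_\Omega\big(\varepsilon^2|\nabla v|^2+(1-|v|)^2\big)\dd p+\frac14\iint_{Q_\Omega}(v(p)-v(q))^2\gamma(p-q)\dd p\dd q .
\]
It is purely local for $\gamma=0$ and purely nonlocal for $\varepsilon=0$. For the Allen--Cahn equation with a smooth potential, the minimality of saddle-shaped solutions was raised as a question in~\cite{CT}, and nonplanar minimizers in $\R^8$ were constructed in~\cite{LWW}.

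Let $\mathcal Lv:=-\varepsilon^2\Delta v+c_\gamma v-\gamma*v$, and let $\mathcal G_0$ be the decaying fundamental solution of $1+c_\gamma-\varepsilon^2\Delta$. It is a nonnegative radial measure of mass $1/(1+c_\gamma)$. The resolvent $(1+\mathcal L)^{-1}$ is the convolution with the probability measure
\[
\mathcal G:=\mathcal G_0+\mathcal G_0*\gamma*\mathcal G_0+\mathcal G_0*\gamma*\mathcal G_0*\gamma*\mathcal G_0+\dots
\]
This measure is the sum of a nonnegative multiple of $\delta_0$ and an integrable kernel $\Gamma$ that satisfies~\eqref{H1}.

\begin{proposition}\label{prop:saddle}
The function $g:=\mathcal G*u$ has the sign of $\Phi$ on $\{\Phi\neq0\}$, and
\[
\mathcal F(g;\Omega)\leq\mathcal F(g+\phi;\Omega)
\]
for every $\phi\in L^2(\R^n)$ with compact support in $\Omega$, where $\phi\in H^1(\R^n)$ if $\varepsilon>0$.
\end{proposition}
\begin{proof}
The first claim is Corollary~\ref{cor:sharp} for the kernel $\Gamma$. The function $g$ is bounded, it is Lipschitz if $\varepsilon>0$, and $\mathcal Lg=u-g$.

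As in the two-field formulation of~\cite{SV}, we write the potential as a squared distance to a pure phase. Choose a pure phase $v\in\mathcal K(u,\Omega)$ with $v\,(g+\phi)\geq0$, and set $\psi:=v-u$. Then $(1-|g|)^2=(g-u)^2$ and $(1-|g+\phi|)^2=(g-u+\phi-\psi)^2$. With $(\cdot,\cdot)$ denoting the $L^2$ pairing, we obtain
\[
\mathcal F(g+\phi;\Omega)-\mathcal F(g;\Omega)=\tfrac12(\mathcal L\phi,\phi)+\tfrac12\|\phi-\psi\|_{L^2}^2+(u-g,\psi).
\]
By Plancherel's theorem, the sum of the first two terms is at least its value at $\phi=\mathcal G*\psi$, which is $\frac12(\psi-\mathcal G*\psi,\psi)$. Since $\mathcal G$ has mass one,
\begin{multline*}
\tfrac12(\psi-\mathcal G*\psi,\psi)+(u-\mathcal G*u,\psi)\\
=\frac14\iint_{Q_\Omega}\big[(v(p)-v(q))^2-(u(p)-u(q))^2\big]\Gamma(p-q)\dd p\dd q .
\end{multline*}
Both $u$ and $v$ are pure phases, so the right-hand side equals $\Per_\Gamma(v;\Omega)-\Per_\Gamma(u;\Omega)$. It is nonnegative by Theorem~\ref{thm:main}.
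\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
We have shown that the Simons cone in $\R^8$, and the cylinders over it, minimize every radial nonlocal perimeter. For kernels with a finite first moment, this determines the first dimension with a singular minimizing cone. The proof expresses minimality as a sign condition on the multiplier of the obstacle constraint and verifies this condition one sphere at a time.

Several questions are not addressed here. The estimates of Section~\ref{sec:spheres} are specific to $\R^4\times\R^4$, so we make no claim about the Simons cones in $\R^{2m}$ for $m\geq5$. For $\xi>0$, relation~\eqref{steady} is no longer a sign condition, and our argument does not decide whether~\eqref{GL} has a saddle-shaped minimizer. Finally, it would be interesting to know whether the entire minimal graphs of~\cite{BDG,dPW} have a counterpart in $\R^9$ for every radial kernel.

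\end{document}
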